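\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\mf}{\mathfrak}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathrm{N}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
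\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Hecke eigenvalues over number fields in arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL_2$ over a number
field of degree $m\geq 3$. We prove that the Dirichlet coefficients of
$L(\pi,s)$ have level of distribution $4/(3m+4)$ to prime moduli, and to all
squarefree moduli prime to the ramification. This exceeds the level $2/(2m+1)$
given by the functional equation and Deligne's bound. For quadratic fields we
exceed it when the modulus has a suitable factor. The Ramanujan--Petersson
conjecture is not assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let $\sum_{n\geq1}\lambda(n)n^{-s}$ be an automorphic $L$-function of degree
$d$ over $\Qq$, and let $V\in C_c^\infty(\Rr_{>0})$. For $(t,q)=1$, the
discrepancy of the coefficients in the class $t$ modulo $q$ is
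\begin{equation}\label{Delta}
\Delta(X,t;q)=\sum_{n\equiv t\bmod q}\lambda(n)V\Bigl(\frac nX\Bigr)
-\frac1{\varphi(q)}\sum_{(n,q)=1}\lambda(n)V\Bigl(\frac nX\Bigr).
\end{equation}
One says that $\theta$ is a \emph{level of distribution} for a given set of
moduli if, for each $\eta>0$, there is $\delta>0$ such that
$\Delta(X,t;q)\ll(X/q)^{1-\delta}$ for every $q\leq X^{\theta-\eta}$ in this
set and every $t$.

The functional equations of the twists by Dirichlet characters turn
\eqref{Delta} into a sum of hyper-Kloosterman sums of rank $d$. Deligne's
estimate then yields $\Delta\ll q^{(d-1)/2+\eps}$ (see for instance
\cite{LRS}), that is, the \emph{classical level}
$$\theta=\frac2{d+1}.$$
Going further requires cancellation between these Kloosterman sums. This has
been obtained in situations of the following kinds.
\begin{itemize}
\item The $L$-function is a product. The basic example is $\zeta(s)^3$, treated
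by Friedlander and Iwaniec \cite{FI} and then in \cite{HB,FKM2}. The case of
$\zeta(s)L(f,s)$ is in \cite{KMS}.
\item The modulus is a product of two factors of suitable sizes, as in the work
of Lin and Michel \cite{LM}.
\item A subconvex bound for the twists is known which saves more than
$q^{3/4}$. This happens for some $L$-functions of large degree; see
Remark \ref{compare}.
\end{itemize}
None of this applies to a primitive $L$-function of small degree and a prime
modulus.

\subsection{Cusp forms over number fields}
Let $F$ be a number field of degree $m\geq2$ with ring of integers $\OO$. Let
$\pi$ be a cuspidal automorphic representation of $\GL_2$ over $F$, with unitary
central character $\omega$ and conductor $\mf n$. Its $L$-function
$$L(\pi,s)=\sum_{\mf a\subset\OO}\frac{\lambda(\mf a)}{\N\mf a^s}
=\sum_{n\geq1}\frac{\lambda_\pi(n)}{n^s}$$
has degree $2m$ over $\Qq$, so the classical level is $2/(2m+1)$. Write
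$\Delta_\pi$ for the discrepancy of $\lambda_\pi$. We call $q$
\emph{admissible} if it is squarefree and coprime to
$\operatorname{disc}(F)\N\mf n$. All sufficiently large primes are admissible.

\begin{theorem}\label{thm1}
Let $q=q_0q_1$ be any factorization of an admissible integer, and set
$$H=H(q_0,q_1)=q_0^{3m/4}q_1^{m/2}+q_0^{m/2}q_1^{m}.$$
For $(t,q)=1$, $X>0$ and $\eps>0$ we have
$$\Delta_\pi(X,t;q)\ll_{\pi,V,\eps}q^\eps\bigl((XH/q)^{1/2}+H\bigr).$$
In particular, taking $q_1=1$, the sequence $\lambda_\pi(n)$ has level of
distribution
$$\theta_m=\frac4{3m+4}$$
to admissible moduli. This is larger than $2/(2m+1)$ for every $m\geq3$.
\end{theorem}

For cubic fields the level rises from $2/7$ to $4/13$. By \cite{DNS}, this
applies to the Hasse--Weil $L$-function of every elliptic curve over a totally
real cubic field. If $F$ is cyclic of odd prime degree and $\pi$ is not Galois
invariant, then $L(\pi,s)$ is the standard $L$-function of a \emph{cuspidal}
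representation of $\GL_{2m}$ over $\Qq$ \cite{AC}.

\begin{remark}\label{compare}
The Burgess bound over number fields, proved by Yang \cite{Ya}, gives
$\Delta_\pi\ll X^{1/2}q^{3m/8+\eps}$ and hence the level $4/(3m+8)$. This
improves on the classical level only for $m\geq7$, and it is always smaller than
$\theta_m$. For general $\pi$ we know of no earlier level beyond these two. When
$L(\pi,s)$ happens to factor, the large sieve may give more.
\end{remark}

\begin{remark}
If $q$ has a divisor $q_1=q^{1/3+o(1)}$, the theorem gives the level $3/(2m+3)$.
For $m=2$ we have $H=q^{3/2}q_1^{-1/2}+qq_1$, so the classical level $2/5$ is
exceeded whenever $q$ has a divisor in $[q^\kappa,q^{1/2-\kappa}]$ for a fixed
$\kappa>0$. For $m=2$ and $q$ prime we obtain exactly $2/5$, and we do not know
how to improve this.
\end{remark}

For a Dirichlet character $\chi$, write
$L(\pi\times\chi,s)=\sum\lambda_\pi(n)\chi(n)n^{-s}$.

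\begin{corollary}\label{cor}
Assume that $\lambda_\pi(n)\ll_\eps n^\eps$, and fix $s$ with
$1-\theta_m<\operatorname{Re}s<1$. There is $\delta>0$ such that, for $q$ prime,
$$\frac1{q-1}\sum_{\substack{\chi\bmod q\\ \chi\neq1}}L(\pi\times\chi,s)
=1+O_{\pi,s}(q^{-\delta}).$$
\end{corollary}

Thus every large prime modulus carries a twist which does not vanish at $s$. For
$m\geq5$ this region is wider than the region $\operatorname{Re}s>1-2/d$ in
which Luo \cite{Lu} finds infinitely many non-vanishing twists of a cusp form on
$\GL_d$ over $\Qq$.

\subsection{Functions of the norm}
For $q$ squarefree, let
$$K_q(n)=\frac1{\varphi(q)}\sum_{\substack{\chi\bmod q\\ \text{primitive}}}\chi(n)
=\prod_{p\mid q}\Bigl(1_{n\equiv1\bmod p}-\frac{1_{p\nmid n}}{p-1}\Bigr).$$
We will derive Theorem \ref{thm1} from the following estimate.

\begin{theorem}\label{thm2}
With the notation of Theorem \ref{thm1}, and for $q>1$, we have
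$$S(X,t;q):=\sum_{\mf a}\lambda(\mf a)K_q(\bar t\,\N\mf a)
V\Bigl(\frac{\N\mf a}X\Bigr)\ll_{\pi,V,\eps}q^\eps\bigl((XH/q)^{1/2}+H\bigr).$$
\end{theorem}

The proof follows the method of Fouvry, Kowalski and Michel \cite{FKM1} for
algebraic twists of modular forms, which has its origin in work of
Bykovski\u\i\ \cite{By}. Amplification reduces the problem to the correlations
of the Fourier transform of the twisting function with its M\"obius translates.
We implement this with a pre-trace inequality as in \cite{IS}, and an amplifier
supported on primes as in \cite{Ve}. The idea of letting only the factor $q_0$
enter the level of the family is used in \cite{LM}.

Nadarajan \cite{Na} extended \cite{FKM1} to number fields, for trace functions
of bounded conductor on the affine line over one residue field. That result does
not cover Kloosterman sums of the norm. At a split prime these do not factor
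over the prime ideals. At an inert prime $q$ the norm is a polynomial of degree
$1+q+\dots+q^{m-1}$, and the conductor is unbounded. We regard the correlations
instead as exponential sums in $3m-2$ variables over the prime field. The main
point is that these sums are non-degenerate in the sense of Adolphson and
Sperber \cite{AS}, apart from explicit exceptions which are rare enough to be
counted.

\section{Proof of Theorem \ref{thm1}}

Assume Theorem \ref{thm2}. Sorting the non-principal characters modulo $q$ by
their conductor $r$ gives
$$\Delta_\pi(X,t;q)=\sum_{\substack{r\mid q\\ r>1}}\frac1{\varphi(q/r)}
\sum_{(\mf a,q/r)=1}\lambda(\mf a)K_r(\bar t\,\N\mf a)
V\Bigl(\frac{\N\mf a}X\Bigr).$$
Define $\mu_r$ by
$$\sum_{\mf m}\mu_r(\mf m)\N\mf m^{-s}=\prod_{\mf p\mid q/r}
\bigl(1-\lambda(\mf p)\N\mf p^{-s}+\omega(\mf p)\N\mf p^{-2s}\bigr).$$
The inner sum equals
$\sum_{\mf m}\mu_r(\mf m)S(X/\N\mf m,\,t\overline{\N\mf m};\,r)$. Since
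$|\lambda(\mf p)|\leq2\N\mf p^{1/2}$, we have
$$\sum_{\mf m}|\mu_r(\mf m)|\N\mf m^{-1/2}\ll q^\eps,\qquad
\sum_{\mf m}|\mu_r(\mf m)|\ll q^\eps(q/r)^{m/2}.$$
Apply Theorem \ref{thm2} with the factorization $r=(r,q_0)(r,q_1)$, and let
$H_r$ be the corresponding value of $H$. Every exponent in the definition of $H$
is at least $m/2\geq1$. Hence $H_r\leq(r/q)^{m/2}H$, and in particular
$H_r/r\leq H/q$. This proves the stated bound.

If $q_1=1$ then $H\leq2q^{3m/4}$. So for $X\geq X_0:=q^{1+3m/4}=q^{1/\theta_m}$
we have
\begin{equation}\label{level}
\Delta_\pi(X,t;q)\ll q^\eps\,\frac Xq\Bigl(\frac{X_0}X\Bigr)^{1/2},
\end{equation}
which gives the level $\theta_m$.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume that $q$ is admissible. Let $\sigma=\operatorname{Re}s$, and note
that $\sigma>1/2$. Choose $V_0\in C_c^\infty([1/2,2])$ with
$\sum_{j\geq0}V_0(x/2^j)=1$ for $x\geq1$, and take $V(x)=x^{-s}V_0(x)$. The
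average in the corollary equals
$$\sum_{X=2^j}X^{-s}\Delta_\pi(X,1;q).$$
This is clear for $\sigma>1$. It persists for all $s$, because the twists are
entire and of polynomial growth in vertical strips, so that the terms decay
rapidly in $X$ for fixed $q$. Estimated trivially, the terms $X\leq X_0$ give
$1+O(X_0^{1-\sigma+\eps}/q)$, the main term coming from $n=1$. By \eqref{level},
the other terms are $O(X_0^{1-\sigma+\eps}/q)$ in total. This suffices, as
$1-\sigma<\theta_m$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

Implied constants may depend on $F,\pi,V,\eps$, and $\eps$ may change from line
to line. Put $Q=q^m$, $Q_i=q_i^m$ and $R=\OO/q\OO$. We write $\Tr$ and $\N$ also
for the trace and norm from $R$ to $\Zz/q\Zz$, and set
$\psi_q(x)=\exp(2\pi i\Tr(x)/q)$. If $x,x'$ lie in $R$, or are elements of $F$
integral at $q$, then $(x,q)$ and $(x,x',q)$ denote the product of the primes
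$\mf p\mid q$ which divide $x$, respectively both $x$ and $x'$.

For $\tau\in(\Zz/q\Zz)^\times$ define
\begin{equation}\label{defh}
h(z)=\frac1Q\sum_{x\in R}K_q(\bar\tau\,\N x)\psi_q(xz)\qquad(z\in R),
\end{equation}
and extend $h$ by zero to $\Pp^1(R)=\prod_{\mf p\mid q}\Pp^1(\OO/\mf p)$. The
group $\GL_2(R)$ acts on functions on $\Pp^1(R)$ by
$(\gamma h)(z)=h(\gamma^{-1}z)$. Since only units $x$ contribute to
\eqref{defh}, the sum of $h$ over each factor of $\Pp^1(R)$ vanishes. Thus $h$
lies in the tensor product of the Steinberg representations, which is
irreducible of dimension $Q$.

By the Chinese remainder theorem, $h$ is a tensor product of functions of the
same kind for the primes $p\mid q$, with other values of $\tau$. In particular
$h=h_0\otimes h_1$, where $h_i$ has modulus $q_i$. Define
$$\CC_q(\gamma)=\varphi(q)\langle h,\gamma h\rangle
=\varphi(q)\sum_{z\in\Pp^1(R)}h(\gamma z)\overline{h(z)}.$$
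The following lemma is proved in \S\ref{prooflemma}.

\begin{lemma}\label{corr}
Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\GL_2(R)$.
The following hold uniformly in $\tau$.
\begin{enumerate}
\item The function $h$ is supported on $R^\times$, and $|h|^2\ll q^{\eps-1}Q^{-1}$.
Moreover $|\CC_q(\gamma)|\leq1$.
\item $\CC_q(\gamma)\ll q^{1+\eps}Q^{-1/2}\,\N(a,d,q)^{1/2}\,\N(b,c,q)^{1/2}$.
\item $\CC_q(\gamma)\ll q^{\eps}Q^{-1/2}\,\N(a,d,q)^2\,\N(b,q)\,\N(c,q)$.
\item If $b=0$, then
$\CC_q(\gamma)=Q^{-1}\sum_{x\in R^\times}\beta_{a,d}(x)\psi_q(cx)$, where
$\beta_{a,d}(x)\ll q^\eps$ is independent of $c$.
\end{enumerate}
\end{lemma}

We also need to count points of lattices $\Lambda=\xi\mf a$ in
$F_\infty=F\otimes\Rr$, with $\xi\in F_\infty^\times$ and $\mf a$ a fractional
ideal. Write $\vol(\Lambda)$ for the covolume. A non-zero vector of $\Lambda$
has norm $\gg\vol(\Lambda)$, hence length $\gg\vol(\Lambda)^{1/m}$. A packing
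argument gives, for all $r>0$ and $x_0\in F_\infty$,
\begin{equation}\label{lattice}
\#\{x\in x_0+\Lambda:\ |x|\leq r\}\ll1+\frac{r^m}{\vol(\Lambda)},\qquad
\#\{x\in\Lambda:\ 0<|x|\leq r\}\ll\frac{r^m}{\vol(\Lambda)}.
\end{equation}

\subsection{The sum as a value of a cusp form}
Let $G=\GL_2$, let $\Aa$ be the ad\`ele ring of $F$ and $\mf d$ the different,
and put $\ba(x)=\operatorname{diag}(x,1)$. Let $U_v=G(\OO_v)$ for finite
$v\nmid\mf n$, and let $U_v$ be the principal congruence subgroup of level
$\mf n$ for $v\mid\mf n$. Each $U_v$ is given measure $1$. A subscript $q$
denotes the product over the places dividing $q$, and a superscript $q$ the
product over the other finite places.

By Dirichlet's unit theorem there is a smooth function $\Omega$ on
$F_\infty^\times$ with the following properties. It is supported on totally
positive elements, is invariant under $\Rr_{>0}$, and has compact support modulo
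$\Rr_{>0}$. Moreover $\sum_u\Omega(ux)=1$ for totally positive $x$, where $u$
runs over the totally positive units.

The Kirillov model of $\pi_\infty$ contains $C_c^\infty(F_\infty^\times)$.
Indeed, diagonal translation provides a smooth vector which does not vanish near
any given point, and averaging over the unipotent subgroup against a Schwartz
function multiplies it by any prescribed test function. So there is a smooth
$\phi\in\pi$, new at all finite places, whose Whittaker function
$W_\infty W_{\mathrm{fin}}$ for the standard additive character satisfies
$$W_\infty(\ba(x))=\Omega(x)V(|\N x|)|\N x|^{1/2},\qquad
W_{\mathrm{fin}}(\ba(x))=\lambda(x\mf d)\N(x\mf d)^{-1/2}.$$
This vector depends only on $\pi$ and $V$. For $z\in R$, lifted to $\OO_q$, put
$$g_z=\begin{pmatrix}q&z\\0&1\end{pmatrix}\in G(F_q),\qquad
\phi_h=\sum_{z\in R}h(z)\pi(g_z)\phi.$$

It suffices to bound the part $S_{\mf c}$ of $S(X,t;q)$ in which $\mf a$ lies in
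the narrow class of a given ideal $\mf c$ coprime to $q$. Take
$\tau=t\,\overline{\N\mf c}$. Let $y$ be an id\`ele with $y_q=1$, with ideal
$\mf y=\mf c\mf d^{-1}$, and with $y_\infty=q(\N\mf c/X)^{1/m}\in\Rr_{>0}$. Its
id\`elic norm is
\begin{equation}\label{Y}
Y=y_\infty^m/\N\mf y=\N\mf d\cdot Q/X.
\end{equation}
Index the Fourier expansion of $\phi(\ba(y)g_z)$ by $\alpha/q$ with
$\alpha\in F^\times$. Only $\alpha\in\mf c^{-1}$ contribute, and the dependence
on $z$ is through the factor $\psi_q(-\alpha z)$. Summing over $z$, we obtain
\begin{equation}\label{value}
X^{1/2}\phi_h(\ba(y))=\sum_{\alpha\in\mf c^{-1}}\Omega(\alpha)\lambda(\alpha\mf c)
K_q(\bar\tau\,\N\alpha)V\Bigl(\frac{\N(\alpha\mf c)}X\Bigr)=S_{\mf c}.
\end{equation}
We may assume $h\neq0$. By the Dixmier--Malliavin theorem \cite{DM}, $\phi$ is a
finite sum of vectors $\pi(f_\infty)\phi'$, with
$f_\infty\in C_c^\infty(G(F_\infty))$ and $\phi'$ smooth and new at all finite
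places. In bounding $\phi_h(\ba(y))$ we may therefore suppose that
$\phi=\pi(f_\infty)\phi'$, with $f_\infty$ and $\phi'$ fixed.

\subsection{Amplification}
Let $L\geq C_\eps q^\eps$ with $C_\eps$ large. Let $\mathcal L$ be the set of
primes $\mf l\nmid q\mf n$ with $L<\N\mf l\leq2L$. Then
\begin{equation}\label{A}
A:=\sum_{\mf l\in\mathcal L}|\lambda(\mf l)|^2\gg L/\log L.
\end{equation}
This is the prime number theorem for $L(\pi\times\tilde\pi,s)$, which follows
from \cite{Sh} and the Wiener--Ikehara theorem. Prime powers and divisors of
$q\mf n$ are negligible, since the Satake parameters at $\mf l$ are at most
$\N\mf l^{7/64}$ in modulus \cite{BB}.

At a prime $\mf p\mid q$, the lattice
$$\Lambda_z=g_z\OO_{\mf p}^2=\{(u,v)\in\OO_{\mf p}^2:\ u\equiv zv\bmod\mf p\}$$
is the preimage of the line $[z:1]$. Adding $g_\infty=\operatorname{diag}(1,q)$,
we see that $z\mapsto g_zU_{\mf p}$ is a $U_{\mf p}$-equivariant map on
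$\Pp^1(\OO/\mf p)$. If $v\in\pi_{\mf p}$ is a spherical unit vector, double
transitivity shows that $\langle\pi(g_z)v,\pi(g_{z'})v\rangle$ takes a single
value $\rho\in[-1,1]$ for $z\neq z'$. So on the Steinberg representation, the
equivariant map $h'\mapsto\sum h'(z)\pi(g_z)v$ multiplies squared norms by
$1-\rho\leq2$. Let $\xi=\phi'_{h_0}$, formed at the places dividing $q_0$ only.
Taking the tensor product over these places gives
\begin{equation}\label{norm}
\|\xi\|^2\ll q^\eps\|h_0\|^2.
\end{equation}

Define
$$f_{q_0}(u)=Q_0\frac{\langle h_0,uh_0\rangle}{\|h_0\|^2}1_{U_{q_0}}(u),\qquad
f_{q_1}=\sum_{z\in\OO/q_1\OO}h_1(z)1_{g_zU_{q_1}},\qquad
f^q=\sum_{\mf l\in\mathcal L}\frac{\overline{\lambda(\mf l)}}{\N\mf l^{1/2}}T_{\mf l}.$$
Here $T_{\mf l}$ is the characteristic function of $U^q\ba(\varpi_{\mf l})U^q$,
for a uniformizer $\varpi_{\mf l}$. Put $f_q=f_{q_0}\otimes f_{q_1}$ and
$f=f_\infty\otimes f_q\otimes f^q$, and write $f^*(g)=\overline{f(g^{-1})}$. By
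Schur orthogonality, $f_{q_0}*f_{q_0}^*=f_{q_0}$ and $\pi(f_{q_0})\xi=\xi$.
Therefore
$$A\,\phi_h(g)=(\pi(f)\xi)(g)=\int_{G(F)\backslash G(\Aa)}\xi(g')
\sum_{\gamma\in G(F)}f(g^{-1}\gamma g')\,dg'.$$
The integrand vanishes unless $|\det g'|\asymp|\det g|/L$, and the integral of
$|\xi|^2$ over this region is $O(\|\xi\|^2)$. Cauchy's inequality and unfolding
give
\begin{equation}\label{pretrace}
A^2|\phi_h(g)|^2\ll\|\xi\|^2\sum_{\gamma\in G(F)}(f*f^*)(g^{-1}\gamma g).
\end{equation}

Let $M(\mf l,\mf l')$ be the set of $g\in G(\Aa^q)$ with entries in
$\mf l'^{-1}$, with determinant generating $\mf l\mf l'^{-1}$, and with
$g_v\in U_v$ for $v\mid\mf n$. The Hecke relation reads
$$T_{\mf l}*T_{\mf l'}^*=1_{M(\mf l,\mf l')}+1_{\mf l=\mf l'}\,\N\mf l\cdot1_{M(\OO,\OO)}.$$
Set $\Phi=f_\infty*f_\infty^*$ and
$\KK=\varphi(q)Q_0^{-1}\|h_0\|^2\,f_q*f_q^*$, and define
$$\Sigma(\mf l,\mf l')=\sum_{\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G(F)}
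\KK(\gamma)\,\bigl(\Phi\otimes1_{M(\mf l,\mf l')}\bigr)
\begin{pmatrix}a&b/y\\cy&d\end{pmatrix}.$$
Cauchy's inequality gives
$(\sum_{\mathcal L}|\lambda(\mf l)|\N\mf l^{-1/2})^2\ll A$. Combining this with
\eqref{A}, \eqref{norm} and \eqref{pretrace}, we find
\begin{equation}\label{reduction}
|\phi_h(\ba(y))|^2\ll(qL)^\eps\frac{Q_0}{qL}\max|\Sigma(\mf l,\mf l')|,
\end{equation}
where the maximum is over $\mathcal L^2$ and the pair $(\OO,\OO)$.

\begin{lemma}\label{kernel}
For $\gamma\in U_q$ we have $\KK(\gamma)=\CC_q(\gamma)$. In general, suppose
that $\KK(\gamma)\neq0$, and let $\mf r$ be the product of the primes
$\mf p\mid q$ with $\gamma\notin U_{\mf p}$. Then $\mf r\mid q_1$. At the places
dividing $q$, the entries of $\gamma$ lie in $\mf r^{-1}$ and $\det\gamma$ is a
unit. Moreover
$$\KK(\gamma)\ll q^\eps\,\N\mf r^{-1}|\CC_{q_0}(\gamma)|.$$
Finally, $\mf r=\OO$ if $bc=0$.
\end{lemma}

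\begin{proof}
The function $\KK$ vanishes unless $\gamma\in U_{q_0}$, and then
$$\KK(\gamma)=\CC_{q_0}(\gamma)\,\varphi(q_1)\sum h_1(z)\overline{h_1(z')}.$$
The sum is over units $z,z'$ modulo $q_1$ such that
$\gamma\Lambda_{z'}=\Lambda_z$ at every $\mf p\mid q_1$. This gives the first
assertion, and those on the entries and the determinant.

At a given $\mf p$, the class $z'$ determines $z$. Two distinct lattices
$\Lambda_{z'}$ generate $\OO_{\mf p}^2$, so the existence of two solutions
forces $\gamma\in U_{\mf p}$. The sum thus has at most $Q_1/\N\mf r$ terms, and
the bound follows from Lemma \ref{corr}(1).

If $bc=0$, then $\gamma$ preserves a coordinate axis $F_{\mf p}e$. For a unit
$z$ we have $\Lambda_z\cap F_{\mf p}e=\mf p e$ and
$\Lambda_z+\OO_{\mf p}e=\OO_{\mf p}^2$. Hence $\gamma$ preserves
$\OO_{\mf p}e$, and then also $\OO_{\mf p}^2$.
\end{proof}

Now fix $(\mf l,\mf l')$. Suppose that $\gamma$ contributes to
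$\Sigma(\mf l,\mf l')$, and put $\mf s=\mf l'\mf r$. Then
\begin{equation}\label{support}
a,d\in\mf s^{-1},\quad b\in\mf s^{-1}\mf y,\quad c\in\mf s^{-1}\mf y^{-1},\qquad
|a|,\ |d|,\ |b/y_\infty|,\ |cy_\infty|\ll1.
\end{equation}
The determinant $\nu=ad-bc$ generates $\mf l\mf l'^{-1}$ and lies in a fixed
compact subset of $F_\infty^\times$. It therefore takes $O(1)$ values, and we fix
it as well. There are three cases.

\subsection{The case $bc\neq0$}
Fix $\mf r$ and the three ideals
$$\mf e=(a,d,q_0),\qquad \mf f_1=(b,q_0),\qquad \mf f_2=(c,q_0).$$
There are $O(q^\eps)$ choices. Since $\nu$ is a unit at $q_0$, the ideal $\mf e$
is coprime to $\mf f_1\mf f_2$. Put $Z=\N\mf s$ and
$E=\N(\mf e^2\mf f_1\mf f_2)$. Parts (1) and (3) of Lemma \ref{corr} give
\begin{equation}\label{min}
\CC_{q_0}(\gamma)\ll q^\eps\min(1,EQ_0^{-1/2}).
\end{equation}

A non-zero $n\in F$ has $O(Z^\eps)$ factorizations $n=ad$, and $O(Z^\eps)$
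factorizations $n=bc$, subject to \eqref{support}. Indeed, the ideal $a\mf s$
(respectively $b\mf s\mf y^{-1}$) divides $n\mf s^2$, which has norm $O(Z^2)$.
Once that ideal is chosen, $a$ (respectively $b/y_\infty$) is bounded and has
norm $\gg Z^{-2}$, which leaves $O((\log2Z)^m)$ generators.

\subsubsection{If $ad\neq0$}
The element $n=ad$ is bounded, lies in $\mf s^{-2}\mf e^2$, and satisfies
$n-\nu\in\mf s^{-2}\mf f_1\mf f_2$. It is thus confined to one coset of
$\mf s^{-2}\mf e^2\mf f_1\mf f_2$, and by \eqref{lattice} it takes
$O(1+Z^2/E)$ values. Each value comes from $O(Z^\eps)$ matrices. By
\eqref{min}, the sum of $|\CC_{q_0}(\gamma)|$ over these matrices is
\begin{equation}\label{generic}
\ll(qZ)^\eps(1+Z^2Q_0^{-1/2}).
\end{equation}

\subsubsection{If $ad=0$}
Here $bc=-\nu$, so there are $O(Z^\eps)$ pairs $(b,c)$, and $E=\N\mf e^2$. The
matrices with $a=d=0$ contribute $O(Z^\eps)$. Otherwise exactly one of $a,d$ is
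non-zero. By \eqref{lattice} it takes $O(Z/\N\mf e)$ values, and none unless
$\N\mf e\ll Z$. These matrices contribute
$\ll(qZ)^\eps Z\,\N\mf e\,Q_0^{-1/2}$, so \eqref{generic} holds again.

\medskip
We have $Z\leq2L\,\N\mf r$ and $\N\mf r\leq Q_1$. After multiplying by the
factor $\N\mf r^{-1}$ of Lemma \ref{kernel}, the total contribution of
$bc\neq0$ to $\Sigma(\mf l,\mf l')$ is
\begin{equation}\label{case1}
\ll(qL)^\eps\bigl(1+L^2Q_1Q_0^{-1/2}\bigr).
\end{equation}

\subsection{The case $c=0$, $b\neq0$}
In this case and the next, Lemma \ref{kernel} restricts $\gamma$ to $U_q$, where
$\KK=\CC_q$. Also $a\mf l'$ divides $\mf l\mf l'$, and $a$ lies in a fixed
compact subset of $F_\infty^\times$. So there are $O(1)$ pairs $(a,d)$, and both
entries are units at $q$.

For $\mf f\mid q$, there are $O(LY/\N\mf f)$ non-zero $b$ divisible by $\mf f$,
by \eqref{lattice} and \eqref{support}. By Lemma \ref{corr}(2), the contribution
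of this case is
\begin{equation}\label{case2}
\ll q^{1+\eps}Q^{-1/2}\sum_{\mf f\mid q}\N\mf f^{1/2}\frac{LY}{\N\mf f}
\ll q^{1+\eps}LYQ^{-1/2}.
\end{equation}

\subsection{The case $b=0$}
Here we use the cancellation in the sum over $c$. For each of the $O(1)$ pairs
$(a,d)$ which occur, the conditions at the finite places say exactly that $c$
lies in $\mf b=\mf n\mf l'^{-1}\mf y^{-1}$, a fractional ideal prime to $q$. Put
$w(u)=\Phi\left(\begin{smallmatrix}a&0\\u&d\end{smallmatrix}\right)$ for
$u\in F_\infty$. The support and the derivatives of $w$ are bounded uniformly in
$a,d$. By Lemma \ref{corr}(4), the sum over $c$ is
$$\ll\frac{q^\eps}Q\sum_{x\in R^\times}
\Bigl|\sum_{c\in\mf b}w(cy_\infty)\psi_q(cx)\Bigr|.$$
The maps $c\mapsto\psi_q(cx)$ are distinct characters of $\mf b/q\mf b$, and
they are non-trivial because $q>1$. Let $\Lambda=y_\infty\mf b$, whose dual for
the trace form is $\Lambda^*=y_\infty^{-1}\mf b^{-1}\mf d^{-1}$. By Poisson
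summation and the second bound in \eqref{lattice}, the last expression is
\begin{equation}\label{case3}
\ll\frac{q^\eps}{Q\vol(\Lambda)}\sum_{0\neq u\in q^{-1}\Lambda^*}(1+|u|)^{-m-1}
\ll\frac{q^\eps}{Q\vol(\Lambda)\vol(q^{-1}\Lambda^*)}\ll q^\eps.
\end{equation}

\subsection{Collecting the bounds}
Insert \eqref{case1}, \eqref{case2} and \eqref{case3} in \eqref{reduction}. With
\eqref{Y} and \eqref{value}, this gives
$$|S_{\mf c}|^2\ll(qL)^\eps\Bigl(\frac Xq\Bigl(\frac{Q_0}L+LQ_0^{1/2}Q_1\Bigr)
+Q_0Q^{1/2}\Bigr).$$
Choose $L=C_\eps q^\eps(1+Q_0^{1/4}Q_1^{-1/2})$. Then
$$\frac{Q_0}L+LQ_0^{1/2}Q_1\ll q^\eps\bigl(Q_0^{3/4}Q_1^{1/2}+Q_0^{1/2}Q_1\bigr)=q^\eps H,$$
while $Q_0Q^{1/2}=Q_0^{3/2}Q_1^{1/2}\leq H^2$. Summing over the narrow ideal
classes proves Theorem \ref{thm2}, subject to Lemma \ref{corr}.

\subsection{Proof of Lemma \ref{corr}}\label{prooflemma}
All the assertions are multiplicative in $q$. It suffices to prove them for a
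prime $q=p$, with $q^\eps$ replaced by a constant depending only on $m$. Write
$\psi=\psi_p$.

Let $\chi\neq1$ be a character of $\Ff_p^\times$, with Gauss sum $g(\chi)$. The
component of $\chi\circ\N$ on each field $\OO/\mf p$ is non-trivial. Hence
$$\sum_{x\in R}\chi(\N x)\psi(xz)=p^{m/2}\eps_\chi\bar\chi(\N z),\qquad
\eps_\chi=\pm\bigl(g(\chi)/\sqrt p\bigr)^m.$$
The value of $\eps_\chi$ comes from the Hasse--Davenport relation, and the sign
is independent of $\chi$. It follows that
\begin{equation}\label{mellin}
h(z)=\frac{p^{-m/2}}{p-1}\sum_{\chi\neq1}\eps_\chi\bar\chi(\tau\N z).
\end{equation}
For $n\in\Ff_p^\times$, Deligne's bound $|\Kl_j(n;p)|\leq j$ for normalized
hyper-Kloosterman sums \cite{De1} gives
\begin{equation}\label{deligne}
\frac1{p-1}\sum_{\chi\neq1}\Bigl(\frac{g(\chi)}{\sqrt p}\Bigr)^j\bar\chi(n)
=\frac{\Kl_j(n;p)}{\sqrt p}-\frac{(-1)^jp^{-j/2}}{p-1}\ll_jp^{-1/2}.
\end{equation}

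\subsubsection{Proof of (1)}
The support and the size of $h$ follow from \eqref{mellin} and \eqref{deligne}.
Plancherel's formula gives $\|h\|^2\leq1/(p-1)$, and so $|\CC_p|\leq1$.

\subsubsection{Proof of (2)}
By \eqref{mellin},
$$|\CC_p(\gamma)|\leq p^{1-m}\max_{\chi,\chi'\neq1}\prod_{\mf p\mid p}
\Bigl|\sum_{z,\gamma z\in(\OO/\mf p)^\times}
\bar\chi_{\mf p}(\gamma z)\chi'_{\mf p}(z)\Bigr|,$$
where $\chi_{\mf p}$ is the component of $\chi\circ\N$ at $\mf p$. If $\gamma$
does not preserve $\{0,\infty\}$ modulo $\mf p$, the summand is ramified at a
point outside $\{0,\infty\}$, and Weil's bound gives $2\N\mf p^{1/2}$ for the
sum. Otherwise $\mf p$ divides $(a,d,p)$ or $(b,c,p)$, and we use the trivial
bound $\N\mf p$.

\subsubsection{Proof of (3)}
The right-hand side of (3), divided by that of (2), is at least
$$p^{-1}\N(a,d,p)\max\bigl(\N(b,p),\N(c,p)\bigr).$$
So (3) follows from (2), unless
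\begin{equation}\label{good}
bc\in R^\times\quad\text{and}\quad(a,d,p)=\OO.
\end{equation}
Assume \eqref{good}. We must show that $\langle h,\gamma h\rangle\ll p^{-m/2-1}$.

Write $h=h^\sharp-h^\flat/(p-1)$, where for $z\in R$
$$h^\sharp(z)=p^{-m}\sum_{\N x=\tau}\psi(xz),\qquad
h^\flat(z)=\prod_{\mf p\mid p}\Bigl(1_{z\equiv0\bmod\mf p}-\frac1{\N\mf p}\Bigr),$$
and both functions are extended by zero. We have $\|h^\flat\|_1\leq2^m$ and
$\|h\|_\infty\leq p^{-m/2}$. Since $b$ is a unit, $\gamma$ moves $0$ modulo each
$\mf p$, and so $|\langle h^\flat,\gamma h^\flat\rangle|\leq\prod_{\mf p}3/\N\mf p$.
Therefore
$$\langle h,\gamma h\rangle=\langle h^\sharp,\gamma h^\sharp\rangle+O(p^{-m/2-1}).$$
Put $\nu=\det\gamma$ and $u=cz+d$, so that $z=(u-d)/c$ and
$\gamma z=(a-\nu/u)/c$. Then
$\langle h^\sharp,\gamma h^\sharp\rangle=p^{-2m}T$, where
$$T=\sum_{\substack{x,w,u\in R^\times\\ \N x=\N w=\tau}}
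\psi\Bigl(\frac{dx+aw-xu-\nu w/u}c\Bigr).$$
It remains to prove that
\begin{equation}\label{T}
T\ll_mp^{(3m-2)/2}.
\end{equation}

We use the theorem of Adolphson and Sperber \cite{AS} in the form, valid in
every characteristic, given by Denef and Loeser \cite[Theorem 1.3]{DL}.

\begin{quote}
Let $P$ be a Laurent polynomial in $n$ variables over a finite field, and let
$\Gamma$ be the convex hull of $0$ and the exponents of $P$. Assume that
$\dim\Gamma=n$. Assume also that, for each face of $\Gamma$ not containing $0$,
the sum of the terms of $P$ on that face has no critical point in
$\Gm^n(\overline\Ff_p)$. Then the Artin--Schreier sheaf of $P$ on
$\Gm^n/\overline\Ff_p$ has $H^i_c=0$ for $i\neq n$, and
$\dim H^n_c=n!\vol(\Gamma)$.
\end{quote}

The sum $T$ runs over the rational points of a variety over $\Ff_p$. After a
finite extension which splits $R$, this variety has coordinates
$x_i,w_i,u_i\in\Gm$ for $1\leq i\leq m$, subject to
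$\prod x_i=\prod w_i=\tau$. Eliminating $x_m$ and $w_m$ identifies it with
$\Gm^{3m-2}$. The phase becomes $P=\sum_i(A_i+B_i+C_i+D_i)$, where
$$A_i=\frac{d_ix_i}{c_i},\qquad B_i=\frac{a_iw_i}{c_i},\qquad
C_i=-\frac{x_iu_i}{c_i},\qquad D_i=-\frac{\nu_iw_i}{c_iu_i}.$$
These $4m$ monomials are distinct. The conclusion of the theorem is geometric,
and $\vol(\Gamma)\ll_m1$. Hence \eqref{T} will follow from the trace formula and
Deligne's bound on weights \cite{De2}, once the two hypotheses are checked.

For each $i$, the coefficients of $C_i$ and $D_i$ are non-zero, and by
\eqref{good} so is that of $A_i$ or $B_i$. The exponents of $P$ therefore span
those of all the $x_i,w_i,u_i$, and $\dim\Gamma=3m-2$.

A face not containing $0$ is the set where some linear form, which is at most $1$
on $\Gamma$, takes the value $1$. Let $\xi_i$ and $\eta_i$ be the values of this
form on the exponents of $x_i$ and $w_i$. The two product relations give
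\begin{equation}\label{zero}
\sum_i\xi_i=\sum_i\eta_i=0.
\end{equation}
Suppose that the polynomial attached to the face has a critical point. From now
on, $A_i,\dots,D_i$ denote the values of the terms at this point, with the terms
not on the face replaced by $0$. Thus
$$A_i\neq0\ \Rightarrow\ \xi_i=1,\qquad B_i\neq0\ \Rightarrow\ \eta_i=1,\qquad
C_iD_i\neq0\ \Rightarrow\ \xi_i+\eta_i=2.$$
The logarithmic derivatives vanish exactly when there are $\alpha,\beta$,
independent of $i$, with
$$C_i=D_i,\qquad A_i+C_i=\alpha,\qquad B_i+D_i=\beta\qquad(1\leq i\leq m).$$
\begin{itemize}
\item Suppose $\alpha\beta\neq0$. For each $i$, either $C_i=D_i\neq0$ or
$A_iB_i\neq0$. In both cases $\xi_i+\eta_i=2$, contradicting \eqref{zero}.
\item Suppose $\alpha\neq0$ and $\beta=0$. If $C_i=0$, then $A_i\neq0$ and
$\xi_i=1$. If $C_i\neq0$, then $B_i=-D_i\neq0$, so $\eta_i=1$ and
$\xi_i+\eta_i=2$. Hence $\xi_i=1$ for all $i$, contradicting \eqref{zero}. The
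case $\alpha=0$, $\beta\neq0$ is symmetric.
\item Suppose $\alpha=\beta=0$. Then $A_i=B_i=-C_i=-D_i$ for all $i$. The face
carries at least one term, so these values are non-zero for some $i$. The
relation $A_iB_i=C_iD_i$ then gives $a_id_i=\nu_i$, that is, $b_ic_i=0$. This
contradicts \eqref{good}.
\end{itemize}
So there is no critical point, and \eqref{T} follows.

\subsubsection{Proof of (4)}
Let $h^\vee(z)=h(1/z)$ on $R^\times$, and $h^\vee=0$ elsewhere. By
\eqref{mellin},
$$k(x):=\sum_{z\in R}h^\vee(z)\psi(-xz)
=\frac1{p-1}\sum_{\chi\neq1}\eps_\chi^2\,\bar\chi\bigl(\tau\N(-x)\bigr).$$
This function is supported on $R^\times$, and it is $O(p^{-1/2})$ by
\eqref{deligne} with $j=2m$. If $b=0$, the substitution $z\mapsto1/z$ and
Plancherel's formula give
$$\langle h,\gamma h\rangle
=\sum_{z\in R}h^\vee\Bigl(\frac{c+dz}a\Bigr)\overline{h^\vee(z)}
=p^{-m}\sum_{x\in R^\times}k(ax)\overline{k(dx)}\psi(cx).$$
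So (4) holds with $\beta_{a,d}(x)=(p-1)k(ax)\overline{k(dx)}$.\qed

\end{document}
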